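\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\title{\bf Counting curves with a given wildly ramified automorphism group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\K{\mathbb K}
\def\F{\mathbb F}
\def\C{\mathbb C}
\def\PP{\mathbb P}
\def\cA{\mathcal A}
\def\cO{\mathcal O}
\def\gY{\textsf{g}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a finite group whose order is divisible exactly once by the odd prime $p$. In characteristic zero, Riemann's existence theorem and Frobenius' character formula count the actions of $G$ on curves with a given ramification type. We prove a counterpart for wildly ramified actions in characteristic $p$. It covers every wild type that occurs on an ordinary curve, and every wild type that occurs on a curve of genus $\gY$ with $|G|>4(\gY-1)$. The counts are expressed through characters and one polynomial for each $p$-block of defect one. As applications, there is exactly one curve of genus $11^3$ in characteristic $11$ on which the Janko group $J_1$ acts, and the Monster exceeds the Hurwitz bound in characteristic $41$.
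\end{abstract}

\section{Introduction}\label{s1}

Let $\K$ be an algebraically closed field of characteristic $p>2$, and $G$ a finite group. A \emph{$G$-cover} of a (projective, nonsingular, irreducible) curve $X$ is a finite morphism $Y\to X$, with $Y$ nonsingular but possibly disconnected, which is generically a $G$-torsor. To find the curves of a given genus on which $G$ acts, one lists the ramification types allowed by the Riemann-Hurwitz formula. One must then decide how many covers each type has.

In characteristic zero, Riemann's existence theorem and Frobenius' formula give the answer. The same answer holds when $p\nmid |G|$; see \cite{SGA}. For wild ramification the question has been treated group by group, as in the characterization of the Artin-Mumford curve by Arakelian and Korchm\'aros \cite{AK}. The general theorems either bound $|G|$ in terms of the genus \cite{Nak,KM,N26}, or give existence without prescribing the genus \cite{Ray94,Har}. Covers with small conductor have been studied for particular groups in \cite{BP,BW,BO,KuM}.

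In this paper we give a counting formula for all groups $G$ with a Sylow $p$-subgroup $P$ of order $p$. Put $N=N_G(P)$ and $M=N/P$. Let $\lambda:M\to\F_p^*$ describe the action on $P$, and let $L=\ker\lambda$, so that $C_G(P)=P\times L$. Fix compatible primitive roots of unity $\zeta_n\in\K$ for $p\nmid n$.

The \emph{type} of a tame point of $X$ is the conjugacy class $C$ of the inertia generator that acts on the tangent space as $\zeta_n$. Over a wild point choose $y\in Y$ fixed by $P$. Then $G_y/P$ is cyclic of some order $n$, with a generator $t\in M$ acting as $\zeta_n$ on the tangent space of $Y/P$. If $G_y^{(h)}$ is the last nontrivial ramification group, the \emph{jump} is $\sigma=h/n$ and the \emph{type} is $(t,\sigma)$, with $t$ taken up to conjugacy. The pairs that occur locally are those for which $a=(p-1)\sigma$ is a positive integer prime to $p$ and $\lambda(t)=\zeta_{p-1}^{-a}$.

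Given types $\tau_1,\ldots,\tau_r$, take a generic $r$-pointed curve $X$ of genus $g$, and a generic $G$-cover of type $\tau_i$ of the formal disc at the $i$-th point. Define
$$\mu_g(\tau_1,\ldots,\tau_r)=\sum_Y\frac1{|\Aut_G(Y/X)|},$$
where $Y$ runs over the $G$-covers of $X$ that are isomorphic to these local covers at the marked points and unramified elsewhere.

We need Brauer's description of the $p$-blocks of defect one \cite{Br,Dade}. They correspond to the orbits of irreducible characters of $M$ under multiplication by the characters of $M/L$. For such a block $B$, choose $\theta$ in its orbit, let $e$ be the length of the orbit, and put $m=(p-1)/e$. Then $B$ consists of characters $\chi_1,\ldots,\chi_e$ and of $m$ exceptional characters, which are $p$-conjugate. Let $\chi_0$ be one of the latter. There are signs $\varepsilon_0,\ldots,\varepsilon_e$ such that, for $1\ne u\in P$ and $l\in L$, we have $\chi_i(ul)=\varepsilon_i\theta(l)$ for $i\geq1$, while the exceptional characters sum to $\varepsilon_0\theta(l)$ at $ul$. If $m=1$, any character of $B$ may serve as $\chi_0$.

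\begin{theorem}\label{main}
For each block $B$ of defect one there are complex numbers $z_0=0,z_1,\ldots,z_e$ such that $W(z)=\prod_{i=0}^e(z-z_i)$ satisfies
\begin{equation}\label{deg}
W'(z_i)=\varepsilon_i\,\frac{e\,[G:N]\,\theta(1)}{\chi_i(1)}\qquad(0\le i\le e),
\end{equation}
and such that the assertions below hold. Put $\Pi=z\prod_{i=1}^e(z-z_i)^m$, which has degree $p$. Let $\Xi=\Pi^{1/p}=z+\cdots\in\C((1/z))$, and let $\phi_j$ be the polynomial part of $\Xi^j$.
\begin{itemize}
\item[(i)] If $\sigma\le1$ and $C$ is a $p$-regular class, then
$$\mu_0\big((t,\sigma),C\big)=\frac{|C|}{|G|\,|C_L(t)|}\sum_B\theta(t)\sum_{i=0}^e\varepsilon_i\,\chi_i(C)\,\phi_{e\sigma}(z_i).$$
\item[(ii)] Write $z=\Xi\,(1+\sum_{j\geq1}c_j\Xi^{-j})^m$. If $1<\sigma\le2$, the covers of the affine line are counted by
$$\mu_0\big((t,\sigma)\big)=\frac1{|M|\,|C_L(t)|}\sum_B e\,\theta(1)\,\theta(t)\,c_{e(\sigma-1)}.$$
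\item[(iii)] Put $Q=W\Pi'/\Pi$ and $\nu=e(p-1)\theta(1)^2/|N|^2$. Define polynomials $f_\tau$ of degree at most $e$ by
$$f_C(z_i)=\frac{|C|\chi_i(C)}{\chi_i(1)},\qquad
f_{(t,\sigma)}(z_i)=\frac{|N|\,\theta(t)\,Q(z_i)\,\phi_{e\sigma}(z_i)}{(p-1)\,\theta(1)\,|C_L(t)|}.$$
If some $\tau_k$ is wild and all jumps are at most $1$, then for every $g\geq0$
$$\mu_g(\tau_1,\ldots,\tau_r)=\sum_B\sum_{Q(x)=0}\Res_{z=x}\Big(-\frac{WQ'}{\nu}\Big)^{g-1}f_{\tau_1}\cdots f_{\tau_r}\,\frac{dQ}{Q}.$$
\end{itemize}
\end{theorem}

If $e\sigma\notin\mathbb Z$ then $\theta(t)=0$, and the corresponding terms are read as zero.

The theorem covers every wild action of $G$ on an ordinary curve, since there $h=1$ by \cite{Nak}. It also covers every wild action on a curve of genus $\gY$ with $|G|>4(\gY-1)$; see Section \ref{bg}. Connected covers are counted by subtracting those induced from proper subgroups. A cover deforms along with its base and its local covers \cite{BM}, so a type that occurs at all occurs for generic data.

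The theorem does not treat larger jumps, or groups of order divisible by $p^2$ such as that of the Artin-Mumford curve. Also, the character degrees alone leave finitely many choices for the $z_i$. Indeed, (\ref{deg}) gives the system $\sum_{i\geq1}z_i^j/W'(z_i)=\delta_{je}$, $1\le j\le e$, which has known coefficients and nonzero Jacobian. So there are at most $e!$ choices. Section \ref{appl} shows in an example how (i) selects the right one. For unipotent blocks of groups of Lie type, degree formulas of the shape (\ref{deg}) are known from the cyclotomic Hecke algebras of Brou\'e and Malle \cite{BrM}.

\begin{theorem}\label{spor}
\begin{itemize}
\item[(i)] In characteristic $11$ there is, up to isomorphism, exactly one curve of genus $\gY=1331$ whose automorphism group contains $J_1$. Here $|J_1|=132(\gY-1)$.
\item[(ii)] In characteristic $41$ the Monster $\mathbb M$ acts faithfully on a curve of genus $\gY\geq2$ with $|\mathbb M|>130(\gY-1)$.
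\end{itemize}
\end{theorem}

For the proof we count covers of $\PP^1$ with one wild and two tame points in two ways, making the leading Artin-Schreier coefficient first small and then large. The comparison yields the multiplication table of a sequence of Faber polynomials. The results of Raynaud \cite{Ray99} and Wewers \cite{Wew} on three point covers then connect this table with the characters of $G$.

\section{Preliminary Results}\label{bg}

Throughout, $a=(p-1)\sigma$, and $P^t$ is the centralizer of $t$ in $P$. The \emph{mass} of a collection of covers is the sum of $1/|\Aut|$ over its isomorphism classes. A conjugacy class is identified with its sum in the group algebra. For an irreducible character $\chi$ put $\hat\chi=\chi/\chi(1)$. For $\alpha\in Z(\C G)$, let $\tr_G(\alpha)$ be the coefficient of $1$ divided by $|G|$. Thus $\tr_G=|G|^{-2}\sum_\chi\chi(1)^2\hat\chi$. We define $\tr_M$ in the same way.

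For a connected cover of genus $\gY$, the Riemann-Hurwitz formula reads
\begin{equation}\label{rh}
\frac{2\gY-2}{|G|}=2g-2+\sum_{\rm tame}\Big(1-\frac1n\Big)+\sum_{\rm wild}\Big(1+\frac{a-1/n}{p}\Big).
\end{equation}
A point with $\sigma>1$ has $a\geq p+1$ and contributes at least $2$. If $|G|>4(\gY-1)$, such a point is therefore the only branch point, $g=0$, and (\ref{rh}) gives $\sigma\le2$. This justifies the claim made after Theorem \ref{main}.

If two covers have the same local covers, their normalized fibre product is \'etale over each of them. Hence $\mu_g$ is finite, and it may be computed over any algebraically closed field over which generic data are given.

At $x=\infty$, a local cover of type $(t,\sigma)$ with $\sigma\le2$ is induced from the extension of $\K((x^{-1/n}))$ given by
\begin{equation}\label{as}
w^p-w=\gamma x^\sigma+\gamma'x^{\sigma-1},\qquad\gamma\neq0,
\end{equation}
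where we may take $\gamma'=0$ if $\sigma\le1$. It has $|P^t|\,|C_L(t)|$ automorphisms. For a given type, all these covers are equivalent under scalings of $x$ if $\sigma\le1$, and under affine substitutions if $\sigma>1$. Equation (\ref{as}) also defines the \emph{standard} $N$-cover of $\PP^1$. This is the unique extension of the local $N$-cover which is tame at $0$ and unramified away from $0$ and $\infty$; see \cite{Katz}.

A \emph{tail} is a $G$-cover of $\PP^1$ that is wild at $\infty$, has a tame type $C$ at $0$ (possibly $C=1$), and is unramified elsewhere. A \emph{framing} is an isomorphism at $\infty$ with a fixed local cover. For $1\le a\le2p-2$ and $2\le b\le p-1$ define elements of $Z(\C M)$ by
$$V_a(C)=\sum_{t\in M}|C_L(t)|\,\mu_0\big((t,\sigma),C\big)\,t^{-1},\qquad U_b=V_{p-1+b}(1),$$
where the sum is over those $t$ for which $(t,\sigma)$ is a type. The number of framed tails is $|P^t|$ times the coefficient of $t^{-1}$.

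Each $V_a(C)$ is supported on one coset of $L$. Hence replacing $\theta$ by another character in its orbit multiplies $\hat\theta(V_a(C))$ by a root of unity, and $\hat\theta(V_a(C))=0$ unless $m\mid a$. Fourier inversion gives
\begin{equation}\label{inv}
|C_L(t)|\,\mu_0\big((t,\sigma),C\big)=\frac1{|M|}\sum_Be\,\theta(1)\,\theta(t)\,\hat\theta(V_a(C)).
\end{equation}

\begin{lemma}\label{unit}
A tail with $C=1$ and $\sigma\le1$ is induced from $w^p-w=\gamma x$. Hence $V_{p-1}(1)=1/p$, and $V_a(1)=0$ for $a<p-1$.
\end{lemma}
\begin{proof}
Let $G_1$ be the stabilizer of a component. By (\ref{rh}) the component is rational and $2/|G_1|=1-(a-1/n)/p\geq(n+1)/(pn)$. Since $|G_1|\geq pn$, this forces $n=1$, $|G_1|=p$ and $a=p-1$. There is thus exactly one framed tail.
\end{proof}

\begin{lemma}\label{onezero}
Let $\eta\neq0$ be an exact differential on $\PP^1_\K$ with at most one zero, of order $d\le p-1$. Then $\eta$ has only one pole.
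\end{lemma}
\begin{proof}
Suppose that there are $k$ poles. Partial fractions give a primitive $F$ of degree $d+2-k$. At the zero of $\eta$ (at any regular point if $d=0$), $F$ takes its value with multiplicity at least $d+1$. So $k\le1$.
\end{proof}

Let $0\le d_1,d_2\le p-2$ and $2\le b_j\le p-1$. Denote by $E(d_1,d_2;b_1,\ldots,b_k)$ the number of tuples of distinct points $y_1,\ldots,y_k\in\K\setminus\{0,1\}$ for which
\begin{equation}\label{eta}
\eta=x^{d_1}(x-1)^{d_2}\prod_j(x-y_j)^{-b_j}\,dx
\end{equation}
is exact. Given complex numbers $\beta_2,\ldots,\beta_{p-1}$, relate two variables $s$ and $T$ by
\begin{equation}\label{sT}
s=T\Big(1+\sum_b\beta_bT^{-b}\Big).
\end{equation}
Let $\psi_d(s)$ be the polynomial part of $T^d\,dT/ds$. It is monic of degree $d$. Write $\Res$ for the coefficient of $ds/s$ in an expansion at infinity, which equals that of $dT/T$. Then the coefficient of $\psi_d$ in a polynomial $f$ is $\Res fT^{-d-1}ds$. Also $\psi_d(s_0)=\Res T^d\,dT/(s-s_0)$, that is,
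\begin{equation}\label{gen}
\sum_{d\geq0}\psi_d(s_0)T^{-d-1}=\frac1{s-s_0}.
\end{equation}
Counts of the following kind also appear in \cite{BRZ}.

\begin{lemma}\label{faber}
If $d_1+d_2\le p-1$ and $0\le d\le p-2$, the coefficient of $\psi_d$ in $\psi_{d_1}\psi_{d_2}$ is
$$\sum_{k\geq0}\ \sum_{b_1+\cdots+b_k=d_1+d_2-d}\frac{E(d_1,d_2;b_1,\ldots,b_k)}{k!}\,\beta_{b_1}\cdots\beta_{b_k}.$$
\end{lemma}
\begin{proof}
Put $\mathsf h_d=\sum_{i=0}^dS_1^iS_2^{d-i}$. Multiply (\ref{gen}) for $T=1/S_1$ and for $T=1/S_2$, and take partial fractions in $s_0$. The required coefficient is that of $S_1^{d_1}S_2^{d_2}$ in
$$\mathsf h_d\Big/\Big(1-\sum_b\beta_bS_1S_2\mathsf h_{b-2}\Big).$$
So we must show that $E/k!$ is the coefficient of $S_1^{d_1-k}S_2^{d_2-k}$ in $\mathsf h_d\prod_j\mathsf h_{b_j-2}$. This is clear for $k=0$.

For $k\geq1$, an exact form (\ref{eta}) has a primitive $F$ of degree $d_1+d_2+1-k<p$, with poles of orders $d+1$ and $b_j-1$. Apart from the poles, $F$ is ramified only at $0$ and $1$, with indices $d_1+1$ and $d_2+1$. Comparing with the degree shows that $F(0)\neq F(1)$. Thus $E$ counts three point covers of this shape with labelled poles. Their monodromy groups have order prime to $p$, so we may count over $\C$.

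The preimage of the segment $[F(0),F(1)]$ is a plane graph with $k+1$ labelled faces. It has two vertices joined by $k+1$ edges, and these carry $d_1-k$ and $d_2-k$ leaves. The faces contain $d,b_1-2,\ldots,b_k-2$ leaves. There are $k!$ cyclic orders of the faces. It remains to divide the leaves of each face between the two vertices, which gives the stated coefficient.
\end{proof}

\section{Background on the reduction of Galois covers}\label{red}

Let $\Omega$ be the field of Hahn series over $\K$ with real exponents. It is complete and algebraically closed, of infinite transcendence degree over its residue field $\K$. Let $Y\to X$ be a $G$-cover over $\Omega$, unramified outside the marked points. We recall the description of its reduction; see \cite{CTT,Dang}, and \cite{Ray99,Wew} for mixed characteristic.

By semistable reduction, the Berkovich curve of $X$ contains a finite graph $\Gamma$ through the marked points with the following property. The complement of its vertices consists of open discs and annuli (including punctured discs), whose preimages are unions of discs and annuli. Each point $v$ of type $2$ has a residue curve $X_v$, whose points are the directions at $v$. The inertia groups over $v$ have order $1$ or $p$. The \emph{depth} $\delta(v)\geq0$ is continuous on $\Gamma$, linear on its edges, and behaves as follows.
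\begin{itemize}
\item[(D1)] If the inertia is trivial, then $\delta(v)=0$ and $Y$ reduces to a $G$-cover $Y_v\to X_v$. In a wild direction, $\delta$ increases at a rate equal to the jump. In a tame direction it stays $0$, and $Y$ is a Kummer cover of the same type over an annulus.
\item[(D2)] Otherwise $Y$ is induced near $v$ from an $N$-cover $w^p-w=u$. Here $u$ is a $\lambda$-eigenfunction on an $M$-cover, chosen with $|u|$ minimal, and $\delta(v)=\log|u|>0$. Rescaling $u$, reducing and differentiating gives an exact form $\omega\ne0$ on the reduced $M$-cover. In a direction where that cover has index $n$, the depth decreases at the rate $\sigma=({\rm ord}\,\omega+1)/n$. We call this the \emph{slope} of the direction. Again $a=(p-1)\sigma$ is an integer prime to $p$, now of either sign.
\item[(D3)] On $\Gamma$ near a tame marked point, $\delta=0$. Near a wild one with equation $w^p-w=\gamma x^\sigma$, we have $\delta=\log|\gamma x^\sigma|$.
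\end{itemize}
If $X_v=\PP^1$ in (D2), then $\omega=\prod_i(x-x_i)^{\sigma_i-1}dx$ up to a constant, and summing over all directions gives
\begin{equation}\label{vc}
\sum_i(\sigma_i-1)=-2.
\end{equation}
Multiplication by a $p$-th power preserves exactness. Therefore:
\begin{itemize}
\item[(D4)] A differential on $X_v=\PP^1$ whose order at every point $x_i$ is congruent to $-1-a_i$ modulo $p$ is exact.
\end{itemize}

If $\delta(v)=0$, the cover near $v$ is determined by $Y_v$ up to unique isomorphism \cite[Theorem 3.4.1]{Ber}. Its restriction to a thin annulus in a given direction is determined by the local cover of $Y_v$ there, and has the same automorphisms. Covers can be glued along annuli, and the result is algebraic. This gives Raynaud's method of replacing tails \cite[\S3.2]{Ray99}, which is valid in mixed characteristic as well.
\begin{itemize}
\item[(R)] Suppose that $v$ bounds a closed disc $D'$ with at most one branch point, which is tame, and that $Y_v$ is a tail. We call $D'$ a \emph{tail disc}. The extensions of $Y|_{X\setminus D'}$ for which $D'$ is a tail disc, with a given type at a given centre, correspond bijectively to the framed tails of that type. In particular, an $N$-cover of $X\setminus D'$ inducing $Y$ has a unique extension that is standard on $D'$.
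\end{itemize}

\begin{lemma}\label{disc}
Let $D$ be an open disc attached at $v$. Assume that $D$ is unmarked, or has one marked point, which is tame.
\begin{itemize}
\item[(i)] If $\delta(v)=0$, then $\delta=0$ on $D$ and the cover is Kummer over $D$. It is split if $D$ is unmarked.
\item[(ii)] If $\delta(v)>0$, the slope $\sigma$ of $D$ is positive. If $D$ is unmarked, then $\sigma\geq1$, and for $\sigma=1$ the components over $D$ have stabilizers of order $p$.
\item[(iii)] In (ii), assume that $\sigma\le1$ if $D$ is marked, and $1<\sigma\le2$ if not. Then $\delta$ decreases linearly along a path from $v$ to a tail disc of jump $\sigma$, which contains the marked point. All directions leaving the interior of this path have slope $1$.
\end{itemize}
\end{lemma}
\begin{proof}
We use induction on the number of type $2$ vertices of $\Gamma$ in $D$. Suppose that there are none. Then the marked case follows from (D3). In the unmarked case, the stabilizer of a disc over $D$ acts freely on it. So it is trivial, or it has order $p$ and $\sigma=1$.

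Otherwise let $v'$ be the vertex next to $v$. If $\delta(v')=0$, then by induction $Y_{v'}$ is either a Kummer cover or a tail. The claims follow from (D1) and Lemma \ref{unit}.

Let $\delta(v')>0$. Let $\sigma_j=1+b_j/(p-1)$, $1\le j\le k$, be the slopes greater than $1$ of unmarked discs at $v'$. Let $\sigma_0>0$ be the slope of the marked disc, or $1$ if there is none. By (\ref{vc}), $\sigma=\sigma_0+\sum_j(\sigma_j-1)$. Hence $\delta(v)>0$, and (ii) follows.

For (iii) with $D$ marked, (D4) gives an exact form with orders
\begin{equation}\label{bend}
a-1,\quad-1-a_0,\quad-b_1,\ \ldots,\ -b_k.
\end{equation}
Lemma \ref{onezero} yields $k=0$. With $D$ unmarked, the orders $\sum_jb_j-2,-b_1,\ldots,-b_k$ yield $k=1$. In both cases induction applies.
\end{proof}

\begin{lemma}\label{max}
Assume that the marked curve $X$ is maximally degenerate, so that its skeleton $\Gamma_0$ is trivalent, with one leg for each marked point. Assume that all jumps are at most $1$.
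\begin{itemize}
\item[(i)] $\delta$ has no positive local maximum on $\Gamma_0$.
\item[(ii)] Moving inward from a wild point, $\delta=\log|\gamma x^\sigma|$ until the leg ends, $\delta$ reaches $0$, or $\delta$ starts to increase. Up to there, all directions leaving the leg have slope $1$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) At such a maximum the slopes along $\Gamma_0$ are positive, and the others are at least $1$ by Lemma \ref{disc}. By (\ref{vc}) there are three directions along $\Gamma_0$, and $a_1+a_2+a_3+\sum_jb_j=p-1$. The orders $p-1-a_3$, $-1-a_1$, $-1-a_2$ and $-b_j$ contradict (D4) and Lemma \ref{onezero}.

(ii) Consider the first point with $\delta>0$ at which a direction of slope greater than $1$ leaves the leg. We obtain (\ref{bend}) with $k\geq1$, where $a_0$ belongs to the inward direction. Lemma \ref{onezero} forces $a_0<0$.
\end{proof}

\section{Covers with three branch points}\label{three}

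Here we prove the three relations from which Theorem \ref{main} will be deduced. Let $\cA^{\rm reg}\subset Z(\C G)$ be the span of the $p$-regular classes, and extend $\mu_g$ and $V_a$ linearly. Define a commutative product $*$ on $\cA^{\rm reg}$ by
$$\tr_G\big((\alpha_1*\alpha_2)\alpha_3\big)=\mu_0(\alpha_1,\alpha_2,\alpha_3)\qquad\text{for all }\alpha_3\in\cA^{\rm reg}.$$
Its unit is $1$, because tame covers with two branch points are Kummer covers. Put $[C]=C$. For a wild type $\tau$, and with $C$ running over the $p$-regular classes, put
$$[\tau]=\sum_C\frac{|G|}{|C|}\,\mu_0(\tau,C^{-1})\,C,\qquad\mathcal H=\sum_C\frac{|G|}{|C|}\,C*C^{-1}.$$

\begin{proposition}\label{glue}
The product $*$ is associative. If all jumps are at most $1$, then
$$\mu_g(\tau_1,\ldots,\tau_r)=\tr_G\big(\mathcal H^{*g}*[\tau_1]*\cdots*[\tau_r]\big).$$
\end{proposition}
\begin{proof}
By adding marked points of type $1$, we may assume that $2g-2+r>0$. Choose generic data over $\Omega$ with $X$ maximally degenerate. Take each $\gamma$ so small that $\log|\gamma x^\sigma|$ vanishes at an interior point of its leg.

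Cut each wild leg at the point where $\delta$ reaches $0$ or starts to increase. On the rest of $\Gamma_0$, a positive maximum of $\delta$ cannot occur at a cut point, and it cannot occur elsewhere by Lemma \ref{max}(i). So $\delta$ vanishes there.

By (D1) and Lemma \ref{disc}(i), $Y$ reduces to tame three point covers at the trivalent vertices and to tails at the cut points. It is Kummer over the edges. Beyond a cut point it is induced from an $N$-cover, by Lemmas \ref{max}(ii) and \ref{disc}(ii). Completing this $N$-cover by a standard cover on the other side gives an $N$-cover of $\PP^1$ with one wild and one tame point. That cover is standard, so it is determined by the prescribed local cover.

Conversely, any such pieces can be glued. An edge of type $C$ admits $|G|/|C|$ gluings. Hence $\mu_g$ is obtained by assigning classes to the edges, multiplying the masses of the pieces and these factors, and summing. Two different degenerations of a four-pointed line give associativity. The sum for a general graph is then the stated trace.
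\end{proof}

The next proposition is the main step. The way it locates the tail discs is an equal characteristic analogue of \cite[\S3]{Wew}.

\begin{proposition}\label{wild}
For $1\le a\le p-1$ and $\alpha_1,\alpha_2\in\cA^{\rm reg}$,
$$V_a(\alpha_1*\alpha_2)=p\sum\frac{E(d_1,d_2;b_1,\ldots,b_k)}{k!}\,V_{a_1}(\alpha_1)V_{a_2}(\alpha_2)U_{b_1}\cdots U_{b_k}.$$
Here $d=p-1-a$ and $d_i=p-1-a_i$. The sum is over $k\geq0$, $1\le a_i\le p-1$ and $2\le b_j\le p-1$ with $\sum_jb_j=d_1+d_2-d$.
\end{proposition}
\begin{proof}
Let $\alpha_i=C_i$ be classes. We count the covers of $\PP^1_\Omega$ with types $C_1,C_2$ at $0,1$, framed at $\infty$ by $w^p-w=\gamma x^\sigma$ of type $(t,\sigma)$. By Proposition \ref{glue}, for generic $\gamma$ their number is $|P^t|$ times the coefficient of $t^{-1}$ in $V_a(C_1*C_2)$. This time take $|\gamma|>1$.

\emph{Step 1: the reduction.} By Lemma \ref{max}, $\delta$ is linear on the whole wild leg. So it equals $\log|\gamma|$ at the Gauss point. Let $\sigma_1,\sigma_2>0$ be the slopes there towards $0$ and $1$. Let $\bar y_1,\ldots,\bar y_k$ be the other finite directions of slope greater than $1$. Write these slopes as $1+\vartheta_j$, with $\vartheta_j=b_j/(p-1)$. By (\ref{vc}), $\sum_jb_j=d_1+d_2-d$. By (D4), the form (\ref{eta}) is exact for $y=\bar y$. It has a pole of order $d+2$ at $\infty$.

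Lemma \ref{onezero} shows that $d_1,d_2\geq0$. Applied to $x^{-p}(x-\bar y_j)^p\eta$, it shows that $b_j\le p-1$. Also $b_j\neq1$, since $p\nmid p-1+b_j$. By Lemma \ref{disc}, each of these $k+2$ directions leads to one tail disc, and outside the tail discs $Y$ is induced from a canonical $N$-cover. The tail disc $D_j$ in the direction $\bar y_j$ has radius $\varrho_j=|\gamma|^{-1/(1+\vartheta_j)}$. Thus
\begin{equation}\label{radii}
|\gamma|^{-1}<\varrho_j\le|\gamma|^{-1/2}.
\end{equation}

\emph{Step 2: the auxiliary covers.} Choose centres $y_j\in D_j$, and replace all tails by standard covers, using (R). The result is an $N$-cover. Its quotient $Z$ by $P$ is a tame $M$-cover, and the $P$-cover of $Z$ is \'etale over the affine line.

We classify these $P$-covers for a given $Z$ framed at $\infty$. Fix a splitting $N=P\rtimes M$, and write $\wp(u)=u^p-u$. The $\lambda$-eigenfunctions that are regular over the affine line and vanish over the $k+2$ centres form the module $\varphi\,\Omega[x]$, where
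$$\varphi=x^{\sigma_1}(x-1)^{\sigma_2}\prod_j(x-y_j)^{\vartheta_j}=x^{\sigma+1}+\cdots.$$
So $\varphi\,\Omega[x]/\wp(\varphi\,\Omega[x])$ classifies the $P$-covers together with an $M$-equivariant trivialization over the centres. These objects have no nontrivial automorphisms.

The eigenfunctions at $\infty$ decompose as
\begin{equation}\label{sum}
x^\sigma\Omega((1/x))=\varphi\,\Omega[x]\oplus\Omega x^\sigma\oplus\cO,\qquad\cO=x^{\sigma-1}\Omega[[1/x]]=\wp(\cO).
\end{equation}
Accordingly write
\begin{equation}\label{RH}
x^{p\sigma}\equiv\varphi R+Hx^\sigma\pmod\cO,
\end{equation}
where $R\in\F_p[y_1,\ldots,y_k][x]$ and $H\in\F_p[y_1,\ldots,y_k]$.

An element $u\in\varphi\,\Omega[x]$ gives the prescribed local cover when it differs from $\gamma x^\sigma$ by a value of $\wp$. By (\ref{sum}), its class then has a unique representative with $u\equiv\gamma x^\sigma-\wp(\xi x^\sigma)\pmod\cO$, for a unique $\xi\in\Omega$. That is,
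\begin{equation}\label{aux}
u=-\xi^p\varphi R,\qquad H\xi^p-\xi=\gamma.
\end{equation}

\emph{Step 3: the position of the discs.} Put $y=\bar y\in\K^k$. Let $F$ be a primitive of $\eta$ with poles of orders $d+1$ and $b_j-1$. Choose a polynomial $\ell$ of degree at most one such that $F-\ell^p$ vanishes at $0$ and $1$. The function
$$u_0=\Big(\frac{\varphi}{x(x-1)}\Big)^p(F-\ell^p)$$
has orders exactly $\sigma_1$, $\sigma_2$ and $1+\vartheta_j$ at $0$, $1$ and $\bar y_j$. Hence it lies in $\varphi\,\K[x]$. At $\infty$ we have $u_0\equiv cx^\sigma+c'x^{p\sigma}\pmod\cO$ with $c\ne0$. By (\ref{sum}) and (\ref{RH}), $u_0=c'\varphi R$ and $c+c'H=0$. Therefore, at $\bar y$:
\begin{equation}\label{simple}
H\neq0,\qquad R(0)R(1)\neq0,\qquad\text{each $\bar y_j$ is a simple root of $R$.}
\end{equation}

Differentiate (\ref{RH}) with respect to $y_l$ at $\bar y$. By (\ref{simple}), the function
$$\partial_l(\varphi R)=\varphi\,\big(\partial_lR-\vartheta_lR/(x-\bar y_l)\big)$$
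lies in $\varphi\,\K[x]$. It also lies in $\Omega x^\sigma\oplus\cO$, so it vanishes. Hence the map $y\mapsto(R(y_j))_j$ has a diagonal Jacobian at $\bar y$, with nonzero entries $(1+\vartheta_j)R'(\bar y_j)$.

Return to the centres $y_j\in D_j$. Now $|H|=1$, so $|\xi^p|=|\gamma|$ in (\ref{aux}). If $|R(y_j)|>\varrho_j$, then the term $(x-y_j)^{\vartheta_j}$ of $u$ would dominate just outside $D_j$. The slope there would be $\vartheta_j$ instead of $1+\vartheta_j$. So $|R(y_j)|\le\varrho_j$ for all $j$.

The Jacobian and (\ref{radii}) first give $\max_j|y_j-\bar y_j|\le|\gamma|^{-1/2}$. The terms of higher order in $y-\bar y$ are then at most $|\gamma|^{-1}<\varrho_j$, and so $|y_j-\bar y_j|\le\varrho_j$. Thus $\bar y_j\in D_j$, and we may always take $y=\bar y$.

\emph{Step 4: the count.} Conversely, take any $\bar y$ counted by $E$. Let $Z$ be an $M$-cover, framed at $\infty$, with monodromy $t_1^{-1},\ldots,t_{k+2}^{-1}$ at the centres, where each $t_i$ forms a type with the corresponding slope. As $p\nmid|M|$, these covers correspond to the tuples with $t_1^{-1}\cdots t_{k+2}^{-1}=t^{-1}$.

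By (\ref{simple}), equation (\ref{aux}) has $p$ solutions, and each has the slopes and tail discs of Step 1. Forgetting the trivializations divides the mass by $\prod_i|P^{t_i}|$. Framing the $P$-cover at $\infty$ multiplies it by $|P^t|$. By (R), the $i$-th disc can be filled in a number of ways equal to $|P^{t_i}|$ times the coefficient of $t_i^{-1}$ in $V_{a_1}(C_1)$, $V_{a_2}(C_2)$ or $U_{b_j}$. Summing over $Z$ and dividing by the $k!$ orderings of the discs gives the formula.
\end{proof}

Let $\cA$ consist of those $\alpha\in Z(\C G)$ whose coefficient $\alpha(ul)$, for $1\neq u\in P$ and $l\in L$, does not depend on $u$. Equivalently, $\hat\chi(\alpha)$ is the same for $p$-conjugate characters $\chi$. So $\cA$ is a semisimple algebra. We have $\cA=\cA^{\rm reg}\oplus\cA^{\rm sing}$, where the second summand is supported on the $p$-singular elements. Put
$$V_0(\alpha)=\sum_{l\in L}\alpha(ul)\,l\in Z(\C M).$$
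Extend $\mu_0$, and $V_a$ for $a\geq1$, by zero on $\cA^{\rm sing}$.

\begin{proposition}\label{zero}
There are numbers $\Delta=\Delta(a_1,a_2,a_3;b_1,\ldots,b_k)$ such that, for $\alpha_1,\alpha_2,\alpha_3\in\cA$,
\begin{equation}\label{bad}
\tr_G(\alpha_1\alpha_2\alpha_3)=\mu_0(\alpha_1,\alpha_2,\alpha_3)+(p-1)\sum\frac{\Delta}{k!}\tr_M\Big(\prod_{i=1}^3V_{a_i}(\alpha_i)\prod_{j=1}^kU_{b_j}\Big).
\end{equation}
The sum is over $k\geq0$, $a_i\geq0$ and $b_j\geq2$ with $\sum_ia_i+\sum_jb_j=p-1$. Moreover,
\begin{itemize}
\item[(i)] $\Delta(a_1,a_2,0)=1$ if $a_1,a_2\geq1$ and $a_1+a_2=p-1$;
\item[(ii)] $\Delta(p-1-b,0,0;b)=b-1$ for $2\le b\le p-1$.
\end{itemize}
\end{proposition}
\begin{proof}
Work over an algebraically closed valued field of characteristic zero with residue field $\K$. By Riemann's existence theorem, the left side of (\ref{bad}) is the mass of the $G$-covers of $\PP^1$ unramified outside $0,1,\infty$, weighted by the coefficients of the $\alpha_i$. Those with good reduction contribute $\mu_0(\alpha_1,\alpha_2,\alpha_3)$, by \cite{SGA}.

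The other covers are described in \cite{Ray99} and \cite[Theorem 2]{Wew}; see also \cite[\S1]{BW}. Each $p$-regular marked point lies in its own tail disc, of jump $a_i/(p-1)$. Put $a_i=0$ at a $p$-singular point. There are $k\geq0$ unmarked tail discs, of jumps $1+b_j/(p-1)$, and $\sum_ia_i+\sum_jb_j=p-1$. Outside the tail discs, the cover is induced from a canonical $N$-cover. This description also holds for the cyclic covers that arise when a marked point is unramified.

Let $Z$ be the $M$-cover below this $N$-cover. The possible positions of the discs, and the possible $P$-covers of $Z$, depend only on the $\F_p^*$-cover obtained from $Z$ by $\lambda$. That cover is determined by the $a_i$, the $b_j$ and the discs. Define $(p-1)\Delta$ as the mass of these $P$-covers, summed over the positions of the ordered discs and multiplied by $|P^t|$ for each tail. The covers $Z$ are counted by $\tr_M$, so (R) gives (\ref{bad}).

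Suppose that no jump equals $1$ or $2$. We use the following result of \cite[\S3]{Wew}. The residue classes of the discs are exactly those for which $\omega=\prod_i(x-x_i)^{\sigma_i-1}dx$ is proportional to a logarithmic differential. They determine the discs. The $P$-covers correspond bijectively to the $p-1$ nonzero logarithmic multiples of $\omega$.

So $\Delta$ is the number of positions for which the Cartier operator sends $\prod_i(x-x_i)^{-(p-1)(\sigma_i-1)}dx$ to a nonzero constant multiple of $dx$. In (i) this form is $x^{a_2}(x-1)^{a_1}dx$, which is sent to $dx$. In (ii) with $b<p-1$, place the $p$-singular points at $0$ and $\infty$. The form is
$$x^p\cdot\Big(\frac{x-1}{x-y}\Big)^b\frac{dx}x.$$
The condition is that the second factor has no residue at $y$. That residue is $1-y^{-b}$, and $y\neq1$. So there are $b-1$ positions.

Finally let $b=p-1$. Then $\lambda$ is trivial on the monodromy of $Z$, and by (R) we are counting the $P$-covers of $\PP^1$ branched at all three points. They have mass $(p-1)(p-2)/p$, and $|P^t|=p$. Hence $\Delta=p-2$.
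\end{proof}

\section{Proof of Theorem \ref{main}}

Fix a block $B$ of defect one, with idempotent $1_B$, and put $\cA_B=\cA1_B$. The maps $\hat\chi_0,\ldots,\hat\chi_e$ identify $\cA_B$ with $\C^{e+1}$. Put $m_0=m$, $m_i=1$ for $i\geq1$, and
$$q_i=\frac{\varepsilon_i\chi_i(1)}{e[G:N]\theta(1)}.$$
Let $\kappa\in\cA^{\rm sing}$ be the element for which $V_0(\kappa)$ is the idempotent of the orbit of $\theta$, namely $\frac{e\theta(1)}{|M|}\sum_{l\in L}\theta(l^{-1})l$. The group $G$ has $(p-1)[G:N]$ elements of order $p$. Brauer's character values and the orthogonality relations in $L$ therefore show that $\kappa\in\cA_B$ and
\begin{equation}\label{kappa}
\hat\chi_i(\kappa)=\frac m{m_iq_i},\qquad\tr_G(\alpha\kappa)=\nu\sum_{i=0}^eq_i\,\hat\chi_i(\alpha)\quad(\alpha\in\cA).
\end{equation}
In particular, $\kappa$ is invertible in $\cA_B$.

Take $\beta_b=\hat\theta(U_b)$ in (\ref{sT}), and put $z=s^m$. Since $\beta_b=0$ unless $m\mid b$, the polynomial $\psi_d$ lies in $\C[z]$ when $m\mid d$. Hence, for $\alpha\in\cA$,
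$$f(\alpha)=p\sum_{a=0}^{p-1}\hat\theta(V_a(\alpha))\,\psi_{p-1-a}$$
is a polynomial in $z$ of degree at most $e$. We have $f(1)=1$ by Lemma \ref{unit}, and $f(\kappa)=p\psi_{p-1}$.

\begin{lemma}\label{ring}
The map $f$ vanishes on $\cA(1-1_B)$, and maps $\cA_B$ bijectively onto the polynomials of degree at most $e$. The space $\cA_B^{\rm reg}=\cA_B\cap\cA^{\rm reg}$ corresponds to the polynomials of degree less than $e$. Let $\alpha_1,\alpha_2\in\cA_B^{\rm reg}$ with $\deg f(\alpha_1)+\deg f(\alpha_2)\le e$. Then
$$f(\alpha_1\alpha_2)=f(\alpha_1)f(\alpha_2),$$
and $\alpha_1*\alpha_2$ is the $p$-regular part of $\alpha_1\alpha_2$.
\end{lemma}
\begin{proof}
If $f(\alpha)=0$, then $V_a(\alpha)V_0(\kappa)=0$ for $0\le a\le p-1$. By (\ref{bad}), $\tr_G(\alpha\kappa\alpha_3)=0$ for all $\alpha_3\in\cA$. So $\alpha\kappa=0$, and $\alpha1_B=0$. As $\dim\cA_B=e+1$, this proves the first assertion. It holds for every block of defect one. Hence, for $\alpha\in\cA_B$, the characters of $M$ outside the orbit of $\theta$ vanish on all $V_a(\alpha)$ with $a\le p-1$. The second assertion follows.

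Now apply (\ref{bad}) to $\alpha_1,\alpha_2$. By the degree condition, the only terms that remain have $a_1+a_2=p-1$ and $a_3=k=0$. Taking $\alpha_3\in\cA^{\rm reg}$ shows that $\alpha_1\alpha_2=\alpha_1*\alpha_2+\alpha'$ with $\alpha'\in\cA^{\rm sing}$.

For $\alpha_3\in\cA^{\rm sing}$, counting elements gives $\tr_G(\alpha'\alpha_3)=\frac{p-1}p\tr_M(V_0(\alpha')V_0(\alpha_3))$. So Proposition \ref{zero}(i) yields
$$V_0(\alpha')=p\sum_{a_1+a_2=p-1}V_{a_1}(\alpha_1)V_{a_2}(\alpha_2).$$
This says that $\psi_{p-1}$ has the same coefficient in $f(\alpha_1\alpha_2)$ and in $f(\alpha_1)f(\alpha_2)$. The coefficients of $\psi_d$ for $d\le p-2$ agree by Proposition \ref{wild} and Lemma \ref{faber}.
\end{proof}

Let $\mathbf z\in\cA_B$ satisfy $f(\mathbf z)=z$. By Lemma \ref{ring}, $f(\mathbf z^j)=z^j$ for $j\le e$. So $\mathbf z$ generates $\cA_B$, the numbers $z_i=\hat\chi_i(\mathbf z)$ are distinct, and
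\begin{equation}\label{eval}
\hat\chi_i(\alpha)=f(\alpha)(z_i)\qquad(\alpha\in\cA).
\end{equation}

For $j<e$ the element $\mathbf z^j$ lies in $\cA^{\rm reg}$, so $\tr_G(\mathbf z^j\kappa)=0$. By (\ref{kappa}), $\sum_iq_iz_i^j=0$. Moreover $\sum_iq_i\hat\chi_i(\kappa)=1+em=p$, and $f(\kappa)$ has leading coefficient $p$. So $\sum_iq_iz_i^e=1$. These equations force $q_i=1/W'(z_i)$, which is (\ref{deg}). Interpolating (\ref{kappa}) now gives
\begin{equation}\label{Q}
p\psi_{p-1}=f(\kappa)=W(z)\sum_{i=0}^e\frac{m/m_i}{z-z_i}.
\end{equation}

\begin{lemma}\label{origin}
If $m>1$, then $z_0=0$.
\end{lemma}
\begin{proof}
Put $S=z_1+\cdots+z_e$. From (\ref{sT}) we get $\psi_m=z-\beta_m$ and $\psi_{p-1}=z^e-(p-m)\beta_mz^{e-1}+\cdots$. The coefficient of $z^{e-1}$ in (\ref{Q}) gives
$$(p-1)z_0+(p-m)S=p(p-m)\beta_m.$$
Choose $\alpha\in\cA_B$ with $f(\alpha)=\psi_m$. Proposition \ref{zero}(ii) gives $\tr_G(\alpha\kappa^2)=p\nu(m-1)\beta_m$. By (\ref{kappa}) this trace is also $\nu(z_0+mS-p\beta_m)$. Hence $z_0+mS=pm\beta_m$. Eliminating $S$ leaves $p(m-1)z_0=0$.
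\end{proof}

If $m=1$, replace $s=z$ by $s-z_0$. This only adds a term with $b=1$ to (\ref{sT}). So in all cases $z_0=0$ and $W=zW_1(z)$. The right side of (\ref{Q}) is then $Q$, and it equals $\frac d{ds}\big(sW_1(s^m)\big)$. The left side is the derivative of the polynomial part of $T^p$. Therefore
\begin{equation}\label{Tp}
T^p=sW_1\cdot\big(1+O(s^{-p})\big),\qquad T^m=\Xi\cdot\big(1+O(s^{-p})\big),
\end{equation}
where the second relation uses $(sW_1)^m=\Pi$.

\emph{Proof of (ii).} By (\ref{sT}) and (\ref{Tp}), $c_j=\beta_{mj}$ for $mj\le p-1$. Now apply (\ref{inv}).

\emph{Proof of (i).} Let $a=mj$. By the definition of $f$ and by (\ref{Tp}),
$$p\,\hat\theta(V_a(C))=\Res f(C)\,T^{a-p}ds=\Res\frac{f(C)\,\phi_j}{W_1}\frac{ds}s=\sum_{i=0}^e\frac{f(C)(z_i)\,\phi_j(z_i)}{W'(z_i)}.$$
The terms discarded in the second equality are $O(s^{-2})\,ds$. Substituting (\ref{eval}) and (\ref{deg}), and applying (\ref{inv}), gives (i).

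\emph{Proof of (iii).} Let $\tau=(t,\sigma)$ and $j=e\sigma$. We have
$$\sum_i\frac m{m_i}\phi_j(z_i)=\Res\phi_j\frac{d\Pi}\Pi=p\Res\Xi^{j-1}d\Xi=0,$$
where the residues are taken in the variable $z$. In (i) replace $\chi_0$ by the average of the exceptional characters. This changes nothing on $p$-regular classes, and the last identity shows that $\sum_i\varepsilon_i\phi_j(z_i)\chi_i$ now vanishes on $p$-singular elements. By orthogonality, the characters of defect zero vanish on $[\tau]$, and
\begin{equation}\label{tau}
\hat\chi_i([\tau])=\frac{\theta(t)}{|C_L(t)|}\cdot\frac{\varepsilon_i|G|\phi_j(z_i)}{m_i\chi_i(1)}.
\end{equation}
By (\ref{deg}) and (\ref{Q}), this says that $f([\tau])=f_\tau$. Also $f(C)=f_C$, by (\ref{eval}).

By (\ref{bad}), the $*$-product of $\cA_B^{\rm reg}$ with $\cA^{\rm reg}(1-1_B)$ is zero. So $\cA_B^{\rm reg}$ is a direct factor of $(\cA^{\rm reg},*)$. By Lemma \ref{ring}, its product is multiplication modulo $Q=f(\kappa)$ whenever the degrees add up to at most $e$. Since $*$ is associative, $\cA_B^{\rm reg}\cong\C[z]/(Q)$.

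By (\ref{kappa}) and the residue theorem, the trace on this factor is
$$f\longmapsto\nu\sum_i\frac{f(z_i)}{W'(z_i)Q(z_i)}=\sum_{Q(x)=0}\Res_{z=x}\Big(-\frac\nu W\Big)\frac{f\,dz}Q.$$
The component of $\mathcal H$ is the sum of the products of a basis with its dual basis. For the trace $\sum\Res f\,dz/Q$ this sum is $Q'$, so here it is $-WQ'/\nu$. Now (iii) follows from Proposition \ref{glue}. Theorem \ref{main} is proved.

\section{Proof of Theorem \ref{spor}}\label{appl}

The group data below are from \cite{Atlas,DLP}. In both cases $N=\F_p\rtimes\F_p^*$ is a maximal subgroup of $G$. So $L=1$, there is one block of defect one, $e=p-1$, and we may take $\theta=1$.

Let $\tau$ be the unique type with $a=1$, and write $\mu(C)=\mu_0(\tau,C)$. Its inertia group is $N$. A tail of type $\tau$ is therefore either connected or induced from the standard cover, and it has no nontrivial automorphisms. The standard cover contributes $1$ to a class of elements of order $p-1$. By (\ref{tau}) and the sentence containing it,
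\begin{equation}\label{test}
\sum_C\mu(C)\,\overline{\chi(C)}=\begin{cases}\varepsilon_i\phi_1(z_i)&\text{if }\chi=\chi_i,\\0&\text{if $\chi$ has defect zero.}\end{cases}
\end{equation}

(i) Let $J_1$, of order $175560$, act on a curve of genus $1331$. The left side of (\ref{rh}) is $1/66$. This is less than $1/42$, so there is a wild point, and it contributes at least $1+9/110$. Hence $g=0$ and there is at most one other branch point, which is tame. If its order is $n'$, then
$$a-\frac1n=\frac16+\frac{11}{n'},\qquad n=\frac{10}{\gcd(a,10)}.$$
The $11$-regular elements have orders $1,2,3,5,6,7,10,15,19$. The only solution is $a=1$, $n'=15$. Conversely, a connected tail of this kind has genus $1331$.

By (\ref{rh}), a connected tail of type $\tau$ has $n'=15$ or $n'=19$. The character of degree $209$ has defect zero. It takes the values $1,-1,0$ on elements of orders $10,15,19$. So (\ref{test}) gives $\mu(15A)+\mu(15B)=1$. As all local covers of type $\tau$ are equivalent under scaling, there is exactly one curve.

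(ii) Take $\chi_0=1$, and suppose that the Monster has no connected tail of type $\tau$. Since $\phi_1$ is monic of degree one, (\ref{test}) gives $|z_i|\le1+|\chi_i(x)|$ for some $x$ of order $40$. Now $\sum_i|\chi_i(x)|^2\le|C_{\mathbb M}(x)|\le400$. By (\ref{deg}) and the inequalities between means,
$$|\mathbb M|/41=\prod_{i=1}^{40}|z_i|\le(1+\sqrt{10})^{40}<10^{25}.$$
This is false, as $|\mathbb M|>10^{53}$. So a connected tail exists. Its genus is at least $2$, because $\mathbb M$ acts faithfully on no curve of smaller genus. Element orders in $\mathbb M$ are at most $119$, so (\ref{rh}) gives
$$\frac{2\gY-2}{|\mathbb M|}\le\frac{39}{1640}-\frac1{119}<\frac1{65}.$$
Theorem \ref{spor} is proved.

\begin{remark}
For $J_1$, the characters of degree $77$ in (\ref{test}) select the class of order $15$. They also show that exactly one tail has $n'=19$. The first case of (\ref{test}) then determines
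$$W=z(z-1)(z+2)(z-3)(z^2-5)(z^2+3z+1)(z^3-z^2-6z+7).$$
This gives an independent check of (\ref{deg}). At the roots of the successive factors, $15960/W'$ takes the values $-76,133,-76,1,133,56,-120$. These are the signed degrees in the principal $11$-block.

Moreover $z=\Xi+2\Xi^{-1}+\Xi^{-4}+\cdots$. By Theorem \ref{main}(ii), the jumps $6/5$, $13/10$, $7/5$ and $3/2$ have masses $2,0,0,1$. The two covers of jump $6/5$ are induced from the ${\rm PSL}(2,11)$-cover in \cite{BW}. The cover of jump $3/2$ has inertia of order $22$, which lies in no proper subgroup generated by elements of order $11$. So $3/2$ is the least jump of a connected $J_1$-cover of the affine line in characteristic $11$.
\end{remark}

\begin{thebibliography}{99}
\bibitem{AK} N.~Arakelian and G.~Korchm\'aros, A characterization of the Artin-Mumford curve, \emph{J. Number Theory} 154 (2015).
\bibitem{Ber} V.~Berkovich, \'Etale cohomology for non-Archimedean analytic spaces, \emph{Publ. Math. IH\'ES} 78 (1993).
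\bibitem{BM} J.~Bertin and A.~M\'ezard, D\'eformations formelles des rev\^etements sauvagement ramifi\'es de courbes alg\'ebriques, \emph{Invent. Math.} 141 (2000).
\bibitem{BO} I.~Bouw and B.~Osserman, Some 4-point Hurwitz numbers in positive characteristic, arXiv:0906.1793.
\bibitem{BP} I.~Bouw and R.~Pries, Rigidity, reduction, and ramification, \emph{Math. Ann.} 326 (2003).
\bibitem{BW} I.~Bouw and S.~Wewers, Stable reduction of modular curves, arXiv:math/0210363.
\bibitem{Br} R.~Brauer, On groups whose order contains a prime number to the first power I, \emph{Amer. J. Math.} 64 (1942).
\bibitem{BrM} M.~Brou\'e and G.~Malle, Zyklotomische Heckealgebren, \emph{Ast\'erisque} 212 (1993).
\bibitem{BRZ} A.~Buryak, P.~Rossi and D.~Zvonkine, Moduli spaces of residueless meromorphic differentials and the KP hierarchy, \emph{Geom. Topol.} 28 (2024).
\bibitem{CTT} A.~Cohen, M.~Temkin and D.~Trushin, Morphisms of Berkovich curves and the different function, \emph{Adv. Math.} 303 (2016).
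\bibitem{Atlas} J.~Conway, R.~Curtis, S.~Norton, R.~Parker and R.~Wilson, \emph{Atlas of Finite Groups}, Oxford, 1985.
\bibitem{Dade} E.~Dade, Blocks with cyclic defect groups, \emph{Ann. of Math.} 84 (1966).
\bibitem{Dang} H.~Dang, Hurwitz trees and deformations of Artin-Schreier covers, arXiv:2002.03719.
\bibitem{DLP} H.~Dietrich, M.~Lee and T.~Popiel, The maximal subgroups of the Monster, arXiv:2304.14646.
\bibitem{SGA} A.~Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental} (SGA 1), Expos\'e XIII, Lecture Notes in Math. 224, 1971.
\bibitem{Har} D.~Harbater, Abhyankar's conjecture on Galois groups over curves, \emph{Invent. Math.} 117 (1994).
\bibitem{Katz} N.~Katz, Local-to-global extensions of representations of fundamental groups, \emph{Ann. Inst. Fourier} 36 (1986).
\bibitem{KM} G.~Korchm\'aros and M.~Montanucci, Ordinary algebraic curves with many automorphisms in positive characteristic, \emph{Algebra Number Theory} 13 (2019).
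\bibitem{KuM} M.~Kumar and P.~Mandal, The minimum genus of Galois covers of curves, arXiv:2606.10638.
\bibitem{Nak} S.~Nakajima, $p$-ranks and automorphism groups of algebraic curves, \emph{Trans. Amer. Math. Soc.} 303 (1987).
\bibitem{N26} \emph{Nakajima's bound for ordinary curves is not asymptotically sharp}, arXiv:2612.29657.
\bibitem{Ray94} M.~Raynaud, Rev\^etements de la droite affine en caract\'eristique $p>0$ et conjecture d'Abhyankar, \emph{Invent. Math.} 116 (1994).
\bibitem{Ray99} M.~Raynaud, Sp\'ecialisation des rev\^etements en caract\'eristique $p>0$, \emph{Ann. Sci. \'Ecole Norm. Sup.} 32 (1999).
\bibitem{Wew} S.~Wewers, Three point covers with bad reduction, \emph{J. Amer. Math. Soc.} 16 (2003); arXiv:math/0205026.
\end{thebibliography}

\end{document}
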